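\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sha}{\mathcal{A}}
\newcommand{\shj}{\mathcal{J}}
\newcommand{\sho}{\mathcal{O}}
\newcommand{\shs}{\mathcal{S}}
\newcommand{\shu}{\mathcal{U}}
\newcommand{\shom}{\mathcal{H}om}
\newcommand{\stka}{\mathfrak{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\DQ}{DQ}
\DeclareMathOperator{\MC}{MC}
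\DeclareMathOperator{\Kur}{Kur}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Classification of analytic DQ-algebroids]{Classification of analytic deformation quantization algebroids on complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study deformation quantization algebroids on a complex manifold $X$ whose sections obey the factorial estimates of WKB operators, the Poisson bracket being arbitrary. We classify them by Maurer--Cartan elements, subject to the same estimates, in a resolution of the sheaf of polyvector fields. If $X$ is compact, they all come from Gevrey arcs in a finite-dimensional Kuranishi space, formally equivalent ones are equivalent, and they approximate every formal quantization to any order.

\medskip\noindent
{\bf Mathematics Subject Classification}: 53D55, 35A27, 32G05
\end{abstract}

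\maketitle

\section*{Introduction}

A WKB operator of order zero is a series $\sum\hbar^nf_n$ of holomorphic functions with $|f_n|\le C^{n+1}n!$ on compact sets. This estimate, which goes back to \cite{BK}, is what allows one to sum the series up to an exponentially small error. Following \cite{Ka}, Polesello and Schapira \cite{PS} glued the rings of WKB operators into an algebroid on any complex symplectic manifold $X$. Polesello \cite{Po} then proved that the algebroids with this local model, and with an anti-involution, are classified by $H^2(X;k_X^*)$, for a group $k^*$ of scalar series obeying the same estimate.

For a degenerate Poisson bracket there is no single local model. Kontsevich's formality theorem \cite{K1} takes its place, and leads to the existence and classification of \emph{formal} quantization algebroids \cite{K2,CH,BGNT,Y2}. The theory of modules of \cite{KS} is developed in this formal setting. The estimates on Kontsevich's formula that we know of concern linear brackets \cite{ADS} and the contribution of trees \cite{CDF}.

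Our aim is to carry out the classification with the WKB estimates, on any complex manifold and for any bracket. We call the resulting objects analytic DQ-algebroids. Theorem~\ref{th:main} identifies their equivalence classes with the homotopy classes of Maurer--Cartan elements in an explicit Lie algebra of polyvector fields. When $X$ is compact, Theorem~\ref{th:compact} reduces the classification to finitely many scalar series, as in \cite{Po}, and compares it with the formal one:
\begin{itemize}
\item every analytic DQ-algebroid comes from an arc, with factorial growth, in the Kuranishi space
$$\Kur\subset H^0(X;\wedge^2T_X)\oplus H^1(X;T_X)\oplus H^2(X;\sho_X);$$
\item two analytic DQ-algebroids which are formally equivalent are equivalent;
\item every formal DQ-algebroid agrees with an analytic one modulo any given power of $\hbar$.
\end{itemize}
No K\"ahler hypothesis is needed. The second assertion fails without compactness.

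We use Kontsevich's theorem in its formal version, and the bound on its weights found in \cite{ADS}. The passage from local to global follows the pattern of \cite{CFT,Se,BGNT}, with germs in place of jets. The main task is to invert each step without losing the estimates.

Section 1 introduces the Banach spaces in which this is done, and Section 2 treats the local problem. In Section 3 we describe algebroids by algebras with a connection. The classification is proved in Section 4, and the compact case occupies Section 5.

\section{Analytic DQ-algebras}

Let $X$ be a complex manifold of dimension $\ell$. A \emph{symbol} on an open subset of $X$ is a series $f=\sum_{n\ge0}\hbar^nf_n$ of holomorphic functions such that, on each compact set,
\begin{equation}\label{eq:est}
|f_n|\le C^{n+1}n!
\end{equation}
for some $C$. Symbols form a sheaf $\shs_X$. The symbols on a point form a discrete valuation ring $k_0\subset\C[\![\hbar]\!]$. The letter $C$ will denote various constants.

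A \emph{Gevrey operator} is a series $P=\sum\hbar^nP_n$ of differential operators $P_n=\sum p_{n,\alpha}\partial^\alpha$ of order $O(n+1)$, with $|p_{n,\alpha}|\le C^{n+1}n!/\alpha!$ on compact sets. Given the bound on the order, it is equivalent to ask that each point be the centre of polydiscs $\Delta'\Subset\Delta$ with
$$\sup_{\Delta'}|P_nf|\le C^{n+1}n!\,\sup_\Delta|f|.$$
One implication is Cauchy's inequality; for the other, evaluate $P_n(w-a)^\alpha$ at $w=a$. Hence Gevrey operators act on $\shs_X$, form a ring, and do not depend on the coordinates $w$. A series of differential operators has \emph{level} $j$ if $P_n$ has order at most $n+j$ for all $n$.

\begin{definition}\label{def:alg}
An \emph{analytic star product} is an associative product with unit $1$ of the form
$$f*g=fg+\sum_{n\ge1}\hbar^n\sum_{|\alpha|,|\beta|\le n}b_{n,\alpha,\beta}\,\partial^\alpha f\,\partial^\beta g,$$
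where $|b_{n,\alpha,\beta}|\le C^{n+1}n!/(\alpha!\beta!)$ on compact sets. An \emph{analytic DQ-algebra} is a sheaf of $k_0$-algebras $A$, with an identification $A/\hbar A=\sho_X$, which is locally isomorphic to $(\shs_X,*)$ for an analytic star product. Isomorphisms are required to induce the identity on $\sho_X$.
\end{definition}

As above, this does not depend on the coordinates. The condition $|\alpha|,|\beta|\le n$ says that $*$ is natural in the sense of \cite{GR}.

\begin{example}
The Leibniz product $\sum\hbar^{|\alpha|}\partial_u^\alpha f\,\partial_x^\alpha g/\alpha!$ is an analytic star product. Thus the WKB operators of order at most $0$ form an analytic DQ-algebra.
\end{example}

Let $\Delta$ be a polydisc of radius $r\le1$, centred at $0$ for simplicity, and set $\delta(w)=r-\max|w_i|$. We denote by $E_\eps$ the Banach space of series on $\Delta$ for which the Nagumo-type norm
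\begin{equation}\label{eq:norm}
\|f\|_\eps=\sum_n\frac{\eps^n}{n!}\sup_\Delta\,\delta^{2n}|f_n|
\end{equation}
is finite. This norm decreases when $\eps$ does. Elements of $E_\eps$ are symbols on $\Delta$, and a symbol defined near $\overline\Delta$ lies in $E_\eps$ for small $\eps$.

\begin{definition}
An expression $F(u)=\sum_m\hbar^mF_m(u)$ in finitely many functions $u=(u_j)$ is \emph{tame} if $F_m$ is a linear combination of monomials $\partial^{\alpha_1}u_{j_1}\cdots\partial^{\alpha_k}u_{j_k}$ with
\begin{equation}\label{eq:deg}
k\le m+2,\qquad |\alpha_i|\le m,\qquad \textstyle\sum_i|\alpha_i|\le2m,
\end{equation}
whose coefficients are holomorphic on $\Delta$ and bounded by $C^{m+1}m!/\prod\alpha_i!$.
\end{definition}

Analytic star products and Gevrey operators of level $0$ are tame.

\begin{lemma}\label{lem:tame}
{\rm(i)} Let $F$ be tame and $R>0$. For small $\eps$, the map $F$ is holomorphic from the ball $\max\|u_j\|_\eps<R$ to $E_\eps$. On this ball, the supremum and the Lipschitz constant of $F-F_0$ are $O(\eps)$.

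{\rm(ii)} Suppose that $F$ has constant coefficients and satisfies \eqref{eq:deg}. If $|F_m(u)(0)|\le C^{m+1}m!$ for all holomorphic $u$ bounded by $1$ on the unit polydisc, then $F$ is tame.
\end{lemma}

\begin{proof}
(i) If $|f|\le\delta^{-N}$, Cauchy's inequality on a disc of radius $\delta/(N+1)$ gives $|\partial_if|\le e(N+1)\delta^{-N-1}$. Hence $|f|\le\delta^{-2a}$ implies
$$|\partial^\alpha f|\le(2e)^{|\alpha|}\frac{(a+|\alpha|)!}{a!}\,\delta^{-2a-|\alpha|}.$$
Since $|\alpha_i|\le m$, comparing factors one by one gives
$$\prod_i\frac{(a_i+|\alpha_i|)!}{|\alpha_i|!}\le\frac{(m+\sum a_i)!}{m!}.$$
Apply these two inequalities to arguments of the form $\hbar^{a_i}f_i$. They show that the multilinear map $\hbar^m\prod\partial^{\alpha_i}u_i$ has norm at most $(4e^2\eps)^m\prod|\alpha_i|!/m!$ on $E_\eps$. There are at most $C^{m+1}$ monomials satisfying \eqref{eq:deg}, and $|\alpha|!\le\ell^{|\alpha|}\alpha!$. So $\hbar^mF_m$ is bounded by $C^{m+1}\eps^m$ on the ball of radius $2R$. Sum over $m$, and use Cauchy's inequality for the Lipschitz constant.

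(ii) Take $u_j=\sum_{|\alpha|\le m}u_{j,\alpha}w^\alpha$ with $|u_{j,\alpha}|\le2^{-\ell-|\alpha|}$. Then apply Cauchy's inequalities to $F_m(u)(0)$ as a polynomial in the $u_{j,\alpha}$.
\end{proof}

Operators of level $1$ need not be tame, and $1+\hbar\partial^2$ has no Gevrey inverse. Their flows, however, are well behaved.

\begin{lemma}\label{lem:flow}
Let $A(t)$, $0\le t\le1$, be Gevrey operators of level $1$, divisible by $\hbar$, continuous in $t$ and with uniform bounds. Let $G$ be the solution of $\partial_tG=AG$, $G(0)=1$. Then $G(t)$ and $G(t)^{-1}$ are Gevrey operators.
\end{lemma}

\begin{proof}
From a polydisc to a concentric one whose radius is smaller by $\eta\le1$, the operator $A_n$ has norm at most $C^nn!\,\eta^{-n-1}$. The coefficient $G_N$ is a sum of at most $2^N$ integrals of products $A_{n_1}\cdots A_{n_k}$ over a simplex of volume at most $1/k!$, where $n_j\ge1$ and $\sum n_j=N$. It has order at most $2N$. Allow the $j$-th factor to lose $\eta n_j/N$ in radius. Each integral is then bounded by
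$$\frac{C^N}{k!}\prod_jn_j!\Bigl(\frac{N}{\eta n_j}\Bigr)^{n_j+1}\le\frac{C^N}{\eta^{2N}}\,N^N\,\frac{N^k}{k!}\le\Bigl(\frac{Ce^2}{\eta^2}\Bigr)^NN!.$$
The expansion of $G^{-1}$ has the same form.
\end{proof}

We shall also need \emph{families} of symbols and operators, depending on a point of a real manifold. In a smooth family, each derivative with respect to the parameter obeys the estimates locally uniformly. A real-analytic family is one that extends holomorphically, with the estimates, to complex values of the parameter. The results of Sections 1 and 2 hold for both kinds of families, isomorphisms of families being understood as series of differential operators. Indeed, the estimates remain valid for functions with values in a commutative Banach algebra. We take $C^k$ of a small closed ball, or the bounded holomorphic functions on a small complex ball.

\section{The local classification}

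Let $(\shu_n)$ be Kontsevich's $L_\infty$-morphism from polyvector fields to polydifferential operators on open subsets of $\C^\ell$. We recall the following facts from \cite[\S\S4, 6, 7]{K1}.

\begin{itemize}
\item[(K1)] Every cocycle for the Hochschild differential $d_H$ is the sum of a coboundary and of $\shu_1(\gamma)$ for a unique polyvector field $\gamma$.
\item[(K2)] $\shu_n$ is a weighted sum over graphs without loops or multiple edges. These have $n$ aerial vertices carrying the polyvector fields, and ground vertices carrying the arguments. Edges start at aerial vertices and differentiate their target. The weight vanishes if some ground vertex receives no edge.
\item[(K3)] $\shu$ is equivariant under affine transformations. For $n\ge2$, $\shu_n$ vanishes if one entry is a linear vector field, or if all entries are vector fields.
\item[(K4)] Let $\gamma$ have degree one, with coefficients in a pronilpotent commutative dg algebra, and let $R=d\gamma+\frac12[\gamma,\gamma]$ be its curvature. Then $\sum\shu_n(\gamma,\dots,\gamma)/n!$ has curvature $\sum\shu_{n+1}(\gamma,\dots,\gamma,R)/n!$.
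\end{itemize}

For a bivector field $\pi$, not necessarily Poisson, put
$$\shu^\pi_c(\gamma_1,\dots,\gamma_c)=\sum_n\frac{\hbar^n}{n!}\,\shu_{n+c}(\pi,\dots,\pi,\gamma_1,\dots,\gamma_c),$$
and $f*_\pi g=fg+\shu_0^\pi(f,g)$. This product has unit $1$. We normalize components so that $[w_i,w_j]_{*_\pi}=\hbar\pi_{ij}+O(\hbar^2)$.

\begin{lemma}\label{lem:K}
Let $v,v'$ denote vector fields and $b,f,g$ functions. The following expressions are tame in all their arguments, including $\pi$:
\begin{gather*}
f*_\pi g,\qquad\hbar^{-1}[w_i,w_j]_{*_\pi},\qquad\shu_1^\pi(v)(w_i),\qquad\shu_1^\pi(b),\\
\hbar\,\shu_1^\pi(v)(f),\qquad\hbar\,\shu_2^\pi(v,v').
\end{gather*}
If $\pi$ and $v$ have coefficients in $\shs$, then $*_\pi$ satisfies the bounds of Definition~\ref{def:alg}, and $\shu_1^\pi(v)$ is a Gevrey operator of level $1$.
\end{lemma}

\begin{proof}
An aerial vertex emits at most two edges, and at most one towards any given vertex. With (K2), this gives \eqref{eq:deg} in each case, as well as the assertions on orders. It remains to check the bound in Lemma~\ref{lem:tame}(ii).

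We bound the weights as in \cite{ADS}. Up to a factor at most $1$, the weight of a graph with $N$ edges is the integral, over a configuration space of dimension $N$, of the pull-back of the normalized volume form of $(S^1)^N$ by the angle map. The angle of an edge from $p$ to $q$ is the argument of $(q-p)(\bar q-p)$. Fix one aerial point at $\sqrt{-1}$. The preimages of a regular value are then non-degenerate solutions of $N$ quadratic equations in $N$ real unknowns. By B\'ezout's theorem, the weight has modulus at most $2^N$.

For inputs bounded by $1$ on the unit polydisc, a graph with in-degrees $i_1,\dots,i_V$ therefore contributes at most $(2\ell)^N\prod i_j!$ at the origin. The sum of $\prod i_j!$ over all maps from the $N$ edges to the $V$ vertices is
$$V(V+1)\cdots(V+N-1)\le2^{V+N}N!.$$
With $n$ copies of $\pi$ we have $N\le2n+2$ and $V\le n+2$. After division by $n!$, the total is at most $C^{n+1}n!$.
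\end{proof}

To compare two products we put both in symmetric ordering, a normalization used in \cite{Di}. Let $*$ be an analytic star product or one of the products $*_\pi$. Let $Q=w+\hbar u$ with $u\in\shs^\ell$, and let $L_i$ be left multiplication by $Q_i$. Define the \emph{Weyl map} $W_Q$ on polynomials by
$$W_Q\bigl((\xi\cdot w)^k\bigr)=(\xi\cdot L)^k\,1\qquad(\xi\in\C^\ell).$$
Write $W_Q(e^{\xi\cdot w})=e^{\xi\cdot w}\sigma(w,\xi)$. Then $\sigma|_{\xi=0}=1$ and
\begin{equation}\label{eq:sigma}
(\xi\cdot\partial_\xi)\,\sigma=e^{-\xi\cdot w}\,\xi\cdot(L-w)\,(e^{\xi\cdot w}\sigma).
\end{equation}
Since $L-w$ has level $0$ and is divisible by $\hbar$, the coefficient $\sigma_n$ is a polynomial in $\xi$ of degree at most $2n$. Thus $W_Q$ extends to a series of differential operators, equal to $1$ modulo $\hbar$.

\begin{proposition}\label{pr:weyl}
{\rm(i)} For the product $*_\pi$, the expression $W_Qf$ is tame in $(\pi,u,f)$.

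{\rm(ii)} For any analytic star product, $W_Q$ and $W_Q^{-1}$ are Gevrey operators.
\end{proposition}

\begin{proof}
The construction commutes with translations, so we work near $0$. On $E_\eps$, for a polydisc of radius $r$, we have $\|L_i\|\le2r$ when $\eps$ is small. If $|f|\le1$ on the polydisc of radius $4r$, its Taylor expansion gives
$$\|W_Qf\|_\eps\le\sum_\alpha(4r)^{-|\alpha|}(2r)^{|\alpha|}=2^\ell.$$
So $W_Q$ is a Gevrey operator. In case (i), this bound is uniform for $\pi$ and $u$ bounded by $1$ on the unit polydisc.

(i) By \eqref{eq:sigma}, $\sigma_m$ is a linear combination of contractions of $m$ factors, each a derivative of $\pi$ or $u$. Every upper index is contracted with $\xi$, or with a derivative acting on another factor. By skew-symmetry, a term vanishes if the two indices of some $\pi$ both go to $\xi$, or both go to the same factor. This gives \eqref{eq:deg}, and Lemma~\ref{lem:tame}(ii) applies.

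(ii) A series $P$ of level $0$ has a principal symbol $\sum_n\sum_{|\alpha|=n}p_{n,\alpha}\xi^\alpha$. The principal symbols $s_i(w,\xi)$ of the $L_i$ converge for small $\xi$, and $s(w,0)=w$. If
\begin{equation}\label{eq:bal}
\xi\cdot s(w,\xi)=\xi\cdot w,
\end{equation}
the term in $\hbar^k$ of the operator on the right of \eqref{eq:sigma} raises the degree in $\xi$ by at most $k$. The Weyl map then has level $0$. We reduce to this case by a canonical transformation.

Solve $\partial_t\phi=\xi\cdot s(w,\partial_w\phi)$ with $\phi|_{t=0}=0$. The solution depends only on $(w,t\xi)$. At $t=1$ we obtain a holomorphic function $\phi=\xi\cdot w+O(\xi^2)$ with $\xi\cdot\partial_\xi\phi=\xi\cdot s(w,\partial_w\phi)$. Define a canonical transformation by $\chi(\partial_\xi\phi,\xi)=(w,\partial_w\phi)$. Then $s\circ\chi$ satisfies \eqref{eq:bal}.

Conjugating $\chi$ by the dilations $\xi\mapsto t\xi$ gives a symplectic isotopy from the identity to $\chi$, which fixes $\{\xi=0\}$ pointwise. It is generated by a holomorphic Hamiltonian $H_t=O(\xi^2)$. Lemma~\ref{lem:flow} applies to $A(t)=\pm\hbar^{-1}H_t(w,\hbar\partial)$. Let $G$ be its flow at time $1$, and note that $G1=1$.

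Commutation with $A(t)$ preserves level $0$, and acts on principal symbols as the Hamiltonian vector field of $\pm H_t$. Hence, for the appropriate sign, the operators $G^{-1}L_iG$ have level $0$ and principal symbols $s_i\circ\chi$. Their Weyl map is $G^{-1}W_Q$, which therefore has level $0$. It is also a Gevrey operator, hence tame, hence equal to $1+O(\eps)$ on $E_\eps$. So its inverse is a Gevrey operator, and so is $W_Q^{-1}$.
\end{proof}

\begin{corollary}\label{cor:iso}
Every isomorphism $\Phi\colon(\shs,*')\to(\shs,*)$ of analytic DQ-algebras is a Gevrey operator. It has level $0$ if both products are of the form $*_\pi$.
\end{corollary}

\begin{proof}
By \cite[\S2.2]{KS}, applied to the completions, $\Phi$ is a series of differential operators. If $W'_w$ is the Weyl map of $*'$, then $\Phi W'_w=W_{\Phi(w)}$ on polynomials, hence everywhere.
\end{proof}

\begin{proposition}\label{pr:local}
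Let $*$ be an analytic star product and $Q\in w+\hbar\shs^\ell$. There is a unique pair formed by a Poisson bivector $\pi$ with coefficients in $\shs$ and an isomorphism $\Phi\colon(\shs,*_\pi)\to(\shs,*)$ such that $\Phi(w)=Q$.
\end{proposition}

\begin{proof}
Let $W^\pi$ be the Weyl map of $*_\pi$ for the generators $w$. Set
$$\theta_{ij}=W_Q^{-1}\bigl(\hbar^{-1}[Q_i,Q_j]_*\bigr),\qquad\Theta(\pi)_{ij}=(W^\pi)^{-1}\bigl(\hbar^{-1}[w_i,w_j]_{*_\pi}\bigr).$$
Necessarily $\Phi=W_Q(W^\pi)^{-1}$ and $\Theta(\pi)=\theta$. The latter equation determines $\pi$ order by order, which proves uniqueness.

The $\theta_{ij}$ are symbols by Proposition~\ref{pr:weyl}(ii). On a ball of given radius in $E_\eps$, the map $\Theta-\mathrm{id}$ and its Lipschitz constant are $O(\eps)$, by Lemma~\ref{lem:K} and Proposition~\ref{pr:weyl}(i). The contraction principle shows that the solution $\pi$ has coefficients in $\shs$.

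Let $\circ$ and $\circ'$ be the products $*$ and $*_\pi$ pulled back by $W_Q$ and $W^\pi$. They give the same commutators to the coordinates, and both send $(\xi\cdot w,(\xi\cdot w)^k)$ to $(\xi\cdot w)^{k+1}$. Suppose that $\circ'=\circ+\hbar^nc+O(\hbar^{n+1})$. Since $\circ$ is associative, the associator of $\circ'$ is $\pm\hbar^nd_Hc+O(\hbar^{n+1})$. By (K4), its leading term is, up to sign, the image under $\shu_1$ of the leading term of $\frac12\hbar^2[\pi,\pi]$. By (K1), $d_Hc=0$ and $\hbar^2[\pi,\pi]=O(\hbar^{n+1})$.

The bivector attached to $c$ vanishes because the commutators agree. Hence $c=d_HP$ with $P(1)=0$, and we may assume $P(w_i)=0$. The relations $c(\xi\cdot w,(\xi\cdot w)^k)=0$ now give $P((\xi\cdot w)^k)=0$ for all $k$, so $c=0$. By induction, $\circ'=\circ$ and $[\pi,\pi]=0$.
\end{proof}

\section{DQ-algebroids and curved algebras}

An algebroid is a linear stack which is locally non-empty and in which any two objects are locally isomorphic \cite{K2}.

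\begin{definition}
An \emph{analytic DQ-algebroid} on $X$ is a $k_0$-algebroid $\stka$, whose sheaves of endomorphisms are analytic DQ-algebras, together with an equivalence between $\stka/\hbar\stka$ and the algebroid of line bundles. Equivalences are required to respect this datum. We denote by $\DQ^\an(X)$ the set of equivalence classes.
\end{definition}

Such an algebroid is given, on an open covering, by analytic DQ-algebras $A_i$, isomorphisms $\varphi_{ij}\colon A_j\to A_i$ and sections $c_{ijk}\in1+\hbar A_i$ with
$$\varphi_{ij}\varphi_{jk}=\operatorname{Ad}(c_{ijk})\varphi_{ik},\qquad c_{ijk}c_{ikl}=\varphi_{ij}(c_{jkl})c_{ijl}.$$
The part of order at most $0$ of a WKB-algebroid of \cite{Po} is an example. Using $\sho_X[\![\hbar]\!]$ and arbitrary bidifferential star products, one defines in the same way the set $\DQ(X)$ of classes of \emph{formal} DQ-algebroids. Completion gives a map $\DQ^\an(X)\to\DQ(X)$.

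Let $M$ be $X$ or $X\times\R$, and write $(x,y)$ for a point of $M\times X$. Consider the smooth families, with parameter $x$, of symbols in $y$. Their germs along the graph of the projection $M\to X$ form a sheaf $\shj$ on $M$, which is a module over $C^\infty_M$. Let $d$ be the exterior derivative in $x$ at fixed $y$.

We consider triples $(\sha,D,B)$. Here $\sha$ is a sheaf of algebras on $M$, glued from copies of $\shj$ by families of invertible Gevrey operators equal to $1$ modulo $\hbar$. Isomorphisms are given by operators of the same kind. Further, $D$ is a connection on $\sha$ by derivations, and $B$ is a $2$-form with values in $\hbar\sha$. The \emph{shift} of the triple by a $1$-form $a$ with values in $\hbar\sha$ is
$$(\sha,\ D+[a,\cdot\,],\ B+Da+a^2).$$
Shifts compose additively.

\begin{definition}
A \emph{curved algebra} is a triple which is locally isomorphic to a shift of $((\shj,*),d,0)$, for an analytic star product $*$ independent of $x$.
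\end{definition}

\begin{lemma}\label{lem:flat}
Endow $\shj$ with a family of analytic star products. Let $D=d+A$ be a connection by derivations, where $A$ takes values in Gevrey operators of level $1$ divisible by $\hbar$. Let $B$ be a $2$-form with values in $\hbar\shj$ such that $D^2=[B,\cdot\,]$ and $DB=0$. Then $(\shj,D,B)$ is a curved algebra. If $M=X\times\R$, its restrictions to $X\times\{0\}$ and $X\times\{1\}$ are isomorphic up to a shift.
\end{lemma}

\begin{proof}
We work on the product of a small ball in $M$, with radial vector field $\rho$, and a polydisc in $X$. By Lemma~\ref{lem:flow} we may conjugate by the radial parallel transport. Then $\iota_\rho A=0$, so the product is equal everywhere to its value at the centre.

Integration along rays gives a $1$-form $a$ with $\iota_\rho a=0$ and $\iota_\rho da=-\iota_\rho B$. After shifting by $a$, we have $\iota_\rho A=0$ and $\iota_\rho B=0$. Contracting $DB=0$ with $\rho$ shows that the Lie derivative of $B$ along $\rho$ vanishes, so $B=0$. In the same way, $dA+A^2=0$ gives $A=0$.

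For the last assertion, use $\partial_t$ instead of $\rho$, where $t$ is the coordinate on $\R$. The same two operations make the triple independent of $t$ and $dt$.
\end{proof}

\begin{proposition}\label{pr:curved}
The set $\DQ^\an(X)$ is in bijection with the set of curved algebras on $X$ modulo isomorphisms and shifts.
\end{proposition}

\begin{proof}
Given $(\sha,D,B)$, define a prestack as follows. Its objects are the $1$-forms $a$ with values in $\hbar\sha$ such that $B+Da+a^2=0$, and
$$\shom(a,a')=\{f\in\sha;\ Df+a'f-fa=0\}.$$
Modulo $\hbar$, such an $f$ is a holomorphic function on $X$. In a local model, $a=0$ is an object with endomorphisms $(\shs_X,*)$. Any other object is locally isomorphic to it, by solving $df+af=0$ with Lemma~\ref{lem:flow}. So the associated stack is an analytic DQ-algebroid. Shifts do not change it.

Conversely, let $\stka$ be given. By Corollary~\ref{cor:iso}, its gluing data extend from $\shs_X$ to $\shj$. They define an algebroid $\stka^\shj$, and $d$ acts on morphisms between objects coming from $\stka$. We only consider objects trivialized modulo $\hbar$, and isomorphisms equal to $1$ modulo $\hbar$. For two objects $P,P'$ defined near a closed set $K$, and a vector bundle $V$, partitions of unity give
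\begin{equation}\label{eq:van}
H^1(K;\shom(P,P')\otimes V)=0.
\end{equation}
Thus the section $1$ of $\shom(P,P')/\hbar$ lifts, and $P\simeq P'$ near $K$. Objects defined near two closed sets can therefore be glued. Proceeding along a locally finite covering by small compact sets, we obtain a global object $P$, unique up to isomorphism. Let $\sha$ be its sheaf of endomorphisms.

Choose local objects $P_i$ of $\stka$ and isomorphisms $e_i\colon P_i\to P$ in $\stka^\shj$. Each $e_i$ transports $d$ to a flat connection $D_i$ on $\sha$. The forms
$$\alpha_{ij}=e_i\,d(e_i^{-1}e_j)\,e_j^{-1}$$
are an additive cocycle, and $(D_j,0)$ is the shift of $(D_i,0)$ by $-\alpha_{ij}$. By \eqref{eq:van}, $\alpha_{ij}=a_i-a_j$ for $1$-forms $a_i$ with values in $\hbar\sha$. The shifts of $(D_i,0)$ by $-a_i$ glue to a curved algebra $(\sha,D,B)$. Other choices change it by an isomorphism and a shift.

For $f=e_ige_j^{-1}$ one has $Df+a_if-fa_j=e_i(dg)e_j^{-1}$. Hence the objects $a_i$ recover $\stka$. If $\stka$ itself comes from a curved algebra, with local objects $a_i$, then $\stka^\shj$ is the algebroid of its underlying sheaf of algebras. The choice $e_i=1$ then returns the original triple.
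\end{proof}

\section{Classification of analytic DQ-algebroids}

Let $\fg(M)$ be the space of differential forms on $M$ with values in polyvector fields in $y$, with coefficients in $\hbar\shj$. A $q$-form with values in $p$-vectors has degree $p+q-1$. With $d$ and the Schouten bracket in $y$, this is a dg Lie algebra. An element of degree one is a sum
$$\Gamma=\hbar\pi+v+b$$
of a bivector, a $1$-form with values in vector fields, and a $2$-form with values in functions. Let $\MC(\fg(M))$ be the set of solutions of $d\Gamma+\frac12[\Gamma,\Gamma]=0$. Two elements of $\MC(\fg(X))$ are \emph{homotopic} if they are the restrictions to $t=0$ and $t=1$ of an element of $\MC(\fg(X\times\R))$.

Fix a real-analytic Hermitian metric on $X$; one exists by \cite{Gr}. The coefficients of its Chern connection are holomorphic functions of $(y,\bar y)$. Freezing $\bar y$ at a nearby value $z$ gives a holomorphic connection, whose exponential map we denote by $\exp^z$. The equation $y=\exp_x^{\bar x}(w)$ defines a holomorphic chart $w\in T_xX$ centred at $x$, which depends real-analytically on $x$. A \emph{coordinate} on a curved algebra is a global section $Q$ of $\sha\otimes T_X$ equal to $w$ modulo $\hbar$. Coordinates exist by \eqref{eq:van}, and form an affine space.

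Choose a local frame of $T_X$, so that $w\in\C^\ell$. Then $d=d'+v_0$, where $d'$ is the derivative in $x$ at fixed $w$, and $v_0$ is a $1$-form with values in vector fields, independent of $\hbar$. Put $\tilde v=v_0+v$. The element $\Gamma$ is Maurer--Cartan if and only if $\tilde\Gamma=\hbar\pi+\tilde v+b$ is Maurer--Cartan for $d'$. The image of $\tilde\Gamma$ under $\shu$ has components
\begin{equation}\label{eq:quant}
*=*_\pi,\qquad D=d'+\shu_1^\pi(\tilde v),\qquad\pm B=\shu_1^\pi(b)+\tfrac12\shu_2^\pi(\tilde v,\tilde v).
\end{equation}
The sign is chosen so that the Maurer--Cartan equation for this image says that $*$ is associative, $D$ is a derivation, $D^2=[B,\cdot\,]$ and $DB=0$.

\begin{proposition}\label{pr:MC}
Formulas \eqref{eq:quant}, with $Q=w$, define a bijection from $\MC(\fg(M))$ to the set of isomorphism classes of curved algebras on $M$ endowed with a coordinate.
\end{proposition}

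\begin{proof}
A change of frame acts linearly on $w$ and adds a linear vector field to $v_0$. By (K3), the triple \eqref{eq:quant} does not depend on the frame, and $D-d$ and $B$ are divisible by $\hbar$. By (K4) and Lemmas~\ref{lem:K} and~\ref{lem:flat}, it is a curved algebra.

Conversely, let $(\sha,D,B)$ be a curved algebra with a coordinate $Q$. Proposition~\ref{pr:local}, applied in families, gives a unique Poisson bivector $\pi$ and a unique identification $\sha=(\shj,*_\pi)$ with $Q=w$. Write $D=d'+A$. The linear maps $\tilde v\mapsto\shu_1^\pi(\tilde v)(w)$ and $b\mapsto\shu_1^\pi(b)$ are $1+O(\eps)$ on $E_\eps$. Hence there are unique $v$ and $b$, with coefficients in $\hbar\shj$, such that $\shu_1^\pi(\tilde v)(w)=A(w)$ and the last formula of \eqref{eq:quant} holds.

It remains to see that $P=A-\shu_1^\pi(\tilde v)$ and the curvature $R$ of $\tilde\Gamma$ vanish. Let $R_j$ be the part of $R$ of form degree $j$; we know that $R_0=0$. Since $D$ is a derivation, (K4) in form degree $1$ gives
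$$[*_\pi,P]=\pm\shu_1^\pi(R_1).$$
At the lowest order in $\hbar$ at which $(P,R_1)$ is non-zero, this equates a coboundary with a bivector. By (K1) both vanish. At that order $P$ is then a derivation which kills $w$, so it is zero, a contradiction. Thus $P=0$ and $R_1=0$, and the image of $\tilde\Gamma$ is Maurer--Cartan. Finally, (K4) in form degrees $2$ and $3$ gives successively $R_2=0$ and $R_3=0$, because $\shu_1^\pi$ is injective.
\end{proof}

Denote by $\stka_\Gamma$ the algebroid of the curved algebra \eqref{eq:quant}.

\begin{theorem}\label{th:main}
For every complex manifold $X$, the assignment $\Gamma\mapsto\stka_\Gamma$ induces a bijection
$$\MC(\fg(X))/\text{\rm homotopy}\ \simeq\ \DQ^\an(X).$$
\end{theorem}

\begin{proof}
The map is onto by Propositions~\ref{pr:curved} and~\ref{pr:MC}. Homotopic elements give equivalent algebroids, by the last assertion of Lemma~\ref{lem:flat}.

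Suppose that $\stka_{\Gamma_0}$ and $\stka_{\Gamma_1}$ are equivalent. By Proposition~\ref{pr:curved}, the second curved algebra may be identified with the shift of the first by some $a$. Let $Q_0,Q_1$ be their coordinates. Pull the first one back to $X\times\R$, shift it by $ta$, and give it the coordinate $(1-t)Q_0+tQ_1$. Proposition~\ref{pr:MC} turns this into a homotopy from $\Gamma_0$ to $\Gamma_1$.
\end{proof}

For instance, a holomorphic Poisson structure $\pi$ on $X$ defines the element $\Gamma=\hbar\pi$, and $\stka_\Gamma$ is an analytic quantization of $(X,\pi)$.

\begin{remark}\label{rem:formal}
Dropping the estimates and the conditions on orders, the same proof gives the known formal classification. That is, $\DQ(X)$ is the set of homotopy classes in $\MC(\hat\fg(X))$, where $\hat\fg$ is defined like $\fg$ without \eqref{eq:est}. The two bijections commute with completion. Moreover, $\stka_\Gamma/\hbar^N$ depends only on $\Gamma$ modulo $\hbar^N$.
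\end{remark}

\section{The compact case}

From now on $X$ is compact. Let $\fh$ be the dg Lie algebra of real-analytic $(0,q)$-forms with values in $\wedge^\bullet T_X$, with differential $\bar\partial$. Let $p$ be the harmonic projection, $\square$ the Laplacian, and $h=\bar\partial^*(\square+p)^{-1}$. The harmonic space of degree one is
$$H=H^0(X;\wedge^2T_X)\oplus H^1(X;T_X)\oplus H^2(X;\sho_X).$$
For small $t\in H$, Kuranishi's equation
\begin{equation}\label{eq:kur}
\kappa(t)=t-\tfrac12h[\kappa(t),\kappa(t)]
\end{equation}
has a convergent power series solution. This solution is Maurer--Cartan exactly when $p[\kappa(t),\kappa(t)]=0$, and the same holds for formal arcs $t$ (see \cite{GM}). The last equation defines a germ of analytic space $\Kur\subset H$, the Kuranishi space of $X$ as a generalized complex manifold \cite{Gu}. Let $\Kur(k_0)$ be its set of solutions in $\hbar k_0\otimes H$.

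Replacing $f(y,\bar y)\,d\bar y^I$ by $f(y,\bar x)\,d\bar x^I$ embeds $\hbar\fh[\hbar]$ in $\fg(X)$. We will see that $\kappa(t)\in\MC(\fg(X))$ for $t\in\Kur(k_0)$, and we set $\stka_t=\stka_{\kappa(t)}$.

\begin{theorem}\label{th:compact}
Let $X$ be a compact complex manifold.
\begin{itemize}
\item[(i)] Every analytic DQ-algebroid on $X$ is equivalent to $\stka_t$ for some $t\in\Kur(k_0)$.
\item[(ii)] The completion map $\DQ^\an(X)\to\DQ(X)$ is injective.
\item[(iii)] For every $N$, every formal DQ-algebroid is equivalent modulo $\hbar^N$ to some $\stka_t$, with $t$ a convergent arc in $\Kur$.
\end{itemize}
\end{theorem}

The proof needs five lemmas. Let $\fg^\omega\subset\fg(X)$ be the subalgebra of real-analytic families. Treating $z=\bar x$ as an independent variable, its elements are symbols in $(x,z,y)$, and $d=\partial_x+\partial_z$. Let $\fh^\an\subset\fg^\omega$ consist of the elements independent of $x$ and $dx$. These are the series in $\hbar\fh[\![\hbar]\!]$ which satisfy \eqref{eq:est} on a complex neighbourhood of $X$.

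\begin{lemma}\label{lem:omega}
Every analytic DQ-algebroid is equivalent to $\stka_\Gamma$ for some $\Gamma\in\MC(\fg^\omega)$.
\end{lemma}

\begin{proof}
The construction of $\Gamma$ used partitions of unity only through \eqref{eq:van}. So it suffices to prove \eqref{eq:van} for real-analytic families and compact $K$. We may omit $V$, which is a direct summand of a trivial bundle.

Locally, Proposition~\ref{pr:local} identifies $\shom(P,P')$ with an algebra of families in the chart $w$, with a product $*_\pi$. Two such identifications differ by a map $f\mapsto c*_\pi\Phi(f)$, where $\Phi$ is an isomorphism of algebras. By Corollary~\ref{cor:iso}, these transition maps are real-analytic families of Gevrey operators of level $0$, equal to $1$ modulo $\hbar$.

Choose a real-analytic isomorphism $T_X\oplus V'\simeq X\times\C^k$. Let the transition maps act on functions of $(w,w')\in\C^k$, with $w'\in V'$ as a parameter. The sheaf so obtained contains $\shom(P,P')$ as a direct summand, by restriction to $w'=0$.

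Take a \v Cech cocycle of this larger sheaf on a finite covering. Shrink the covering, and choose a small polydisc in $\C^k$ and a small $\eps$. By Lemma~\ref{lem:tame}, the transition maps extend to holomorphic functions of $(x,z)$ with values in $GL(E_\eps)$. They define a holomorphic Banach bundle near $K$ in $X\times\bar X$, in which the cocycle takes its values. Now $K$ has a basis of Stein neighbourhoods \cite{Gr}, and holomorphic Banach bundles on Stein manifolds have no higher cohomology \cite{Bu,Le}. So the cocycle is a coboundary.
\end{proof}

Recall the gauge action of an element $u$ of degree $0$:
$$e^u\cdot\Gamma=e^{\ad u}\Gamma-\frac{e^{\ad u}-1}{\ad u}\,du.$$
Give $\hbar f$ the norm $\|f\|_\eps$. By Lemma~\ref{lem:tame}, the Schouten bracket then has norm $O(\eps)$, so this action preserves the estimates. Computing $e^{tu}\cdot\Gamma$ on $X\times\R$ shows that gauge equivalent elements are homotopic.

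\begin{lemma}\label{lem:gauge}
Let $\fk$ be a dg Lie algebra of series divisible by $\hbar$. Let $h,p$ be coefficientwise operators with
$$dh+hd=1-p,\qquad h^2=hp=ph=dp=pd=0.$$
Let $\fk_\eps\subset\fk$ be Banach spaces whose norms decrease with $\eps$ and in which $\ker d$ is closed. Assume that $h$ and $p$ are uniformly bounded on them, and that the bracket has norm $O(\eps)$.

Let $\Gamma$ be Maurer--Cartan and let $c\in\im p$ have degree $0$, both lying in $\fk_{\eps_0}$. Then there is a unique formal series $u\in c+\im h$ with $h(e^u\cdot\Gamma)=0$. Both $u$ and $e^u\cdot\Gamma$ lie in $\fk_\eps$, where $\eps$ and their norms are controlled by the norms of $\Gamma$ and $c$.
\end{lemma}

\begin{proof}
The equation determines $u$ order by order. Let $Z$ be the part of degree one of $\fk_\eps\cap\ker d\cap\ker p$. For $\eta\in Z$ put $u=c+h\eta$, so that $du=\eta$. The element $\Gamma'=e^u\cdot\Gamma$ is Maurer--Cartan, and equals $\Gamma-\eta+O(\eps)$ on bounded sets. Hence
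$$\eta+dh\Gamma'=\eta+(1-p)\Gamma'+\tfrac12h[\Gamma',\Gamma']=(1-p)\Gamma+O(\eps).$$
The left side is a holomorphic function of $\eta$ with values in $Z$. For small $\eps$ it is therefore a contraction of a ball of $Z$. At its fixed point $dh\Gamma'=0$, whence $h\Gamma'=hdh\Gamma'=0$.
\end{proof}

Note that a Maurer--Cartan element with $h\Gamma=0$ satisfies
\begin{equation}\label{eq:slice}
\Gamma=p\Gamma-\tfrac12h[\Gamma,\Gamma],
\end{equation}
and so is determined by $p\Gamma$.

\begin{lemma}\label{lem:dolb}
Every element of $\MC(\fg^\omega)$ is gauge equivalent to an element of $\MC(\fh^\an)$.
\end{lemma}

\begin{proof}
Write $x=\exp_y^z(\xi)$ with $\xi\in T_yX$. For small $r$, consider the function $\delta=r-\operatorname{dist}(z,\bar y)-|\xi|$ and the norms \eqref{eq:norm} on $\{\delta>0\}$. Since $\delta$ is Lipschitz, the proof of Lemma~\ref{lem:tame} with $m=1$ shows that the bracket has norm $O(\eps)$.

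Let $h_x$ be the Poincar\'e homotopy for $\partial_x$ along the rays in $\xi$, and let $p_x$ be the restriction to $\xi=0$. They are uniformly bounded, because $\delta$ increases as $\xi$ shrinks. Apply Lemma~\ref{lem:gauge}, with $c=0$, to the quotient of $\fg^\omega$ by the ideal generated by the $dz$. We regard the resulting $u$ as an element of $\fg^\omega$ without $dz$. By \eqref{eq:slice}, after this gauge transformation the part of $\Gamma$ without $dz$ is a bivector independent of $x$. Thus
$$\Gamma=\hbar\pi+v^{0,1}+b^{1,1}+b^{0,2},$$
where the exponents are the degrees in $dx$ and $dz$.

The Maurer--Cartan equation gives $\partial_xb^{1,1}=0$. The gauge transformation by $h_xb^{1,1}$ removes $b^{1,1}$ and creates no other term in $dx$. The Maurer--Cartan equation then gives $\partial_x\Gamma=0$.
\end{proof}

\begin{lemma}\label{lem:green}
Any finite subset of $\fh^\an$ lies in a family of Banach spaces satisfying the hypotheses of Lemma~\ref{lem:gauge}, for the operators $h,p$ of Hodge theory. Moreover, $\kappa(t)\in\fh^\an$ for $t\in\hbar k_0\otimes H$.
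\end{lemma}

\begin{proof}
Embed $X$ real-analytically in some $\R^N$, with a real-analytic retraction $\varrho$ from a neighbourhood. For small $\lambda\in\R^N$, let $T_\lambda$ be the pull-back of sections by the diffeomorphism $x\mapsto\varrho(x+\lambda)$, fibres being identified by parallel transport along short geodesics. Fix a Sobolev space $H^k$ with $k>\ell$. For $u\in\fh$ set
$$T_\lambda u=\sum\lambda^\alpha u_\alpha,\qquad|u|_s=\sum s^{|\alpha|}\|u_\alpha\|_{H^k}.$$
A set is bounded for some norm $|\cdot|_s$ with $s>0$ if and only if it extends boundedly to some complex neighbourhood of $X$.

Suppose that the conjugate by $T_\lambda$ of a linear or bilinear operator is a convergent power series in $\lambda$, with values in the bounded operators on $H^k$. Multiplying series shows that the operator is bounded for $|\cdot|_s$, uniformly for small $s$. This applies to real-analytic bilinear bundle maps, and to $p$, which has a real-analytic kernel. It applies also to $h$ and $\nabla h$, where $\nabla$ is the covariant derivative. Indeed, $T_\lambda(\square+p)T_\lambda^{-1}$ is an analytic family of isomorphisms $H^{k+2}\to H^k$.

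Since $\lambda\mapsto\varrho(x+\lambda)$ is a submersion, $T_\lambda\nabla u$ is a combination of $T_\lambda u$ and the $\partial_{\lambda_j}T_\lambda u$ with real-analytic coefficients. Therefore
$$|\nabla u|_{s'}\le\frac{C}{s-s'}\,|u|_s\qquad(s'<s).$$
Fix a small $s$, and give $\hbar\sum\hbar^nu_n$ the norm
$$\sum_n\frac{\eps^n}{n!}\sup_{0\le s'<s}(s-s')^{2n}|u_n|_{s'}.$$
Then $h$ and $p$ are uniformly bounded. The bracket has norm $O(\eps)$ by the proof of Lemma~\ref{lem:tame} with $m=1$, the estimate on $\nabla$ replacing Cauchy's inequality.

Finally, the bilinear map $h[\cdot,\cdot]$ is bounded for the norm $|u|_s+|\nabla u|_s$. So the solution of \eqref{eq:kur} converges in this norm. We may substitute $t\in\hbar k_0\otimes H$ in it, because $t$ has norm $O(\eps)$ in the Banach algebra
$$k_\eps=\Bigl\{\sum a_n\hbar^n;\ \sum\eps^n|a_n|/n!<\infty\Bigr\}.\qedhere$$
\end{proof}

The last lemma is a Gevrey version of Artin's approximation theorem \cite{Ar} in one variable. We include the standard Jacobian argument. Let $\mathcal P$ be the ring of symbols on $\C^m$ whose coefficients are polynomials.

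\begin{lemma}\label{lem:artin}
A system of equations in $\mathcal P$ with a solution $\hat\zeta\in\C[\![\hbar]\!]^m$ has a solution in $k_0^m$.
\end{lemma}

\begin{proof}
By Cauchy's inequalities, an element of $\mathcal P$ defines a holomorphic map on any given ball of $k_\eps^m$, bounded uniformly for small $\eps$.

Let $I\subset\mathcal P$ be the ideal of elements vanishing at $\hat\zeta$. Choose $f=(f_1,\dots,f_k)$ in $I$ with differentials at $\hat\zeta$ independent over $\C(\!(\hbar)\!)$, and with $k$ maximal. Split the variables as $(\zeta',\zeta'')$ so that $J=\det(\partial f/\partial\zeta')$ is non-zero at $\hat\zeta$, of order $e$ in $\hbar$. Let $\zeta^0$ be the truncation of $\hat\zeta$ modulo $\hbar^{2e+1}$, and put
$$\zeta=\zeta^0+(\hbar^{e+1}a,\ \hbar^{2e+1}b).$$
Multiply $f(\zeta)=0$ by $\hbar^{-e-1}(\partial f/\partial\zeta')(\zeta^0)^{-1}$. By Taylor's formula it becomes $a=\mu(b)+\hbar F(a,b)$, where $\mu$ is affine over $k_0$ and $F$ has components in $\mathcal P$. This equation has a unique solution $a(b)$ with components in $\C[b][\![\hbar]\!]$, and $a(0)\in k_0^k$ by contraction. Let $\zeta(b)$ be the corresponding solution of $f=0$. By uniqueness, $\hat\zeta=\zeta(\hat b)$ for some formal $\hat b$.

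For $g\in I$, the determinant $D_jg=\det\bigl(\partial(f,g)/\partial(\zeta',\zeta''_j)\bigr)$ lies in $I$, by maximality of $k$. Moreover
$$J(\zeta(b))\,\partial_{b_j}\bigl(g(\zeta(b))\bigr)=\hbar^{2e+1}(D_jg)(\zeta(b)).$$
By induction on their order, all derivatives of $g(\zeta(b))$ vanish at $\hat b$, for all $g\in I$. Taylor's formula modulo each power of $\hbar$ gives $g(\zeta(b))=0$. So $\zeta(0)$ is the required solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:compact}]
(i) By Lemmas~\ref{lem:omega} and~\ref{lem:dolb}, the algebroid is $\stka_\Gamma$ with $\Gamma\in\MC(\fh^\an)$. By Lemmas~\ref{lem:gauge} and~\ref{lem:green}, we may assume $h\Gamma=0$. Then \eqref{eq:slice} says that $\Gamma=\kappa(t)$, with $t=p\Gamma\in\Kur(k_0)$.

(ii) Let $\fg_0$ be defined like $\fg(X)$, with coefficients independent of $\hbar$. Thus $\hat\fg(X)\subset\hbar\fg_0[\![\hbar]\!]$. The inclusion $\fh\subset\fg_0$ is a quasi-isomorphism, since both are the sections of acyclic resolutions of $\wedge^\bullet T_X$. By the Goldman--Millson theorem, in the form of \cite{Y1}, it induces a bijection on gauge classes of Maurer--Cartan elements over $\hbar\C[\![\hbar]\!]$.

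Suppose that $\stka_t$ and $\stka_{t'}$ are formally equivalent. By Remark~\ref{rem:formal}, $\kappa(t)$ and $\kappa(t')$ are formally homotopic. Integrating the homotopy order by order, they are gauge equivalent in $\hbar\fg_0[\![\hbar]\!]$. Hence $e^{\hat u}\cdot\kappa(t)=\kappa(t')$ for some $\hat u\in\hbar\fh[\![\hbar]\!]$.

For $f$ of degree $-1$, the exponential of $\bar\partial f+[\kappa(t),f]$ fixes $\kappa(t)$. Multiplying $e^{\hat u}$ on the right by such elements, we remove the $\bar\partial$-exact part of $\hat u$ order by order. Identify the harmonic space of degree $0$ with $\C^m$. We may thus assume $\hat u\in\hbar\hat\zeta+\im h$, with $\hat\zeta\in\C[\![\hbar]\!]^m$.

For $\zeta\in\C^m$, let $u(\zeta)$ be the element given by Lemma~\ref{lem:gauge} for $\Gamma=\kappa(t)$ and $c=\hbar\zeta$. Set
$$\Psi(\zeta)=p\bigl(e^{u(\zeta)}\cdot\kappa(t)\bigr)-t'.$$
The coefficients of $\Psi$ are polynomials in $\zeta$, by the order by order construction. They satisfy \eqref{eq:est} on bounded sets, by the uniformity in Lemma~\ref{lem:gauge}. So $\Psi$ has components in $\mathcal P$. By uniqueness, the construction commutes with the substitution of a series for $\zeta$. In particular $\hat u=u(\hat\zeta)$ and $\Psi(\hat\zeta)=0$.

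Lemma~\ref{lem:artin} now gives $\zeta\in k_0^m$ with $\Psi(\zeta)=0$. By Lemma~\ref{lem:gauge}, $u(\zeta)\in\fh^\an$. By \eqref{eq:slice}, $e^{u(\zeta)}\cdot\kappa(t)=\kappa(t')$. Theorem~\ref{th:main} shows that $\stka_t$ and $\stka_{t'}$ are equivalent.

(iii) Represent the formal algebroid by $\Gamma\in\MC(\hat\fg(X))$. By the Goldman--Millson theorem and formal gauge fixing, $e^u\cdot\Gamma=\kappa(\hat t)$ for a formal arc $\hat t$ in $\Kur$ and some $u\in\hbar\fg_0[\![\hbar]\!]$. Acting by a truncation of $u$, we may assume $\Gamma\equiv\kappa(\hat t)$ modulo $\hbar^N$. By Artin's theorem \cite{Ar}, a formal solution of convergent equations agrees to any order with a convergent one. So there is a convergent arc $t$ in $\Kur$ with $t\equiv\hat t$ modulo $\hbar^N$. We conclude by Remark~\ref{rem:formal}.
\end{proof}

\begin{corollary}
Let $X$ be compact, with $H^1(X;T_X)$, $H^1(X;\sho_X)$ and $H^2(X;\sho_X)$ equal to zero; for example, a projective space. Then $\DQ^\an(X)$ is the quotient of
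$$\{\pi\in k_0\otimes H^0(X;\wedge^2T_X);\ [\pi,\pi]=0\}$$
by the group $\exp(\hbar k_0\otimes H^0(X;T_X))$.
\end{corollary}

\begin{proof}
Here $\kappa(t)=t$, and $u(\zeta)=\hbar\zeta$ in the proof above.
\end{proof}

\begin{remark}
Compactness cannot be omitted in Theorem~\ref{th:compact}(ii). Suppose that $H^2(X;\sho_X)$ is not Hausdorff, as happens for some toroidal groups \cite{Kaz}. On a countable Stein covering, the \v Cech differential into $2$-cochains is then not open onto its image. So there are a continuous seminorm $q$ and coboundaries $\beta_n\to0$ such that every primitive of $\beta_n$ has $q\ge(n!)^2$. The cocycle $\exp(\sum_{n\ge1}\hbar^n\beta_n)$ twists the commutative algebra $\shs_X$ into an analytic DQ-algebroid which is formally trivial. Since $\shs_X$ is acyclic on Stein open sets \cite{DS}, an analytic trivialization would give primitives of the $\beta_n$ satisfying \eqref{eq:est}, which is impossible.
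\end{remark}

\begin{thebibliography}{BGNT}

\bibitem[ADS]{ADS} M. Andler, A. Dvorsky and S. Sahi, \emph{Kontsevich quantization and invariant distributions on Lie groups}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).

\bibitem[Ar]{Ar} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968).

\bibitem[BK]{BK} L. Boutet de Monvel and P. Kr\'ee, \emph{Pseudo-differential operators and Gevrey classes}, Ann. Inst. Fourier 17 (1967).

\bibitem[BGNT]{BGNT} P. Bressler, A. Gorokhovsky, R. Nest and B. Tsygan, \emph{Deformation quantization of gerbes}, Adv. Math. 214 (2007); \emph{Formality theorem for gerbes}, Adv. Math. 273 (2015).

\bibitem[Bu]{Bu} L. Bungart, \emph{On analytic fiber bundles I}, Topology 7 (1968).

\bibitem[CH]{CH} D. Calaque and G. Halbout, \emph{Weak quantization of Poisson structures}, J. Geom. Phys. 61 (2011).

\bibitem[CDF]{CDF} A. Cattaneo, B. Dherin and G. Felder, \emph{Formal symplectic groupoid}, Comm. Math. Phys. 253 (2005).

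\bibitem[CFT]{CFT} A. Cattaneo, G. Felder and L. Tomassini, \emph{From local to global deformation quantization of Poisson manifolds}, Duke Math. J. 115 (2002).

\bibitem[Di]{Di} G. Dito, \emph{Kontsevich star product on the dual of a Lie algebra}, Lett. Math. Phys. 48 (1999).

\bibitem[DS]{DS} G. Dito and P. Schapira, \emph{An algebra of deformation quantization for star-exponentials on complex symplectic manifolds}, Comm. Math. Phys. 273 (2007).

\bibitem[GM]{GM} W. Goldman and J. Millson, \emph{The homotopy invariance of the Kuranishi space}, Illinois J. Math. 34 (1990).

\bibitem[Gr]{Gr} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. 68 (1958).

\bibitem[Gu]{Gu} M. Gualtieri, \emph{Generalized complex geometry}, Ann. of Math. 174 (2011).

\bibitem[GR]{GR} S. Gutt and J. Rawnsley, \emph{Natural star products on symplectic manifolds and quantum moment maps}, Lett. Math. Phys. 66 (2003).

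\bibitem[Ka]{Ka} M. Kashiwara, \emph{Quantization of contact manifolds}, Publ. Res. Inst. Math. Sci. 32 (1996).

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Deformation quantization modules}, Ast\'erisque 345 (2012).

\bibitem[Kaz]{Kaz} H. Kazama, \emph{$\bar\partial$ cohomology of $(H,C)$-groups}, Publ. Res. Inst. Math. Sci. 20 (1984).

\bibitem[K1]{K1} M. Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003).

\bibitem[K2]{K2} M. Kontsevich, \emph{Deformation quantization of algebraic varieties}, Lett. Math. Phys. 56 (2001).

\bibitem[Le]{Le} J. Leiterer, \emph{Banach coherent analytic Fr\'echet sheaves}, Math. Nachr. 85 (1978).

\bibitem[Po]{Po} P. Polesello, \emph{Classification of deformation quantization algebroids on complex symplectic manifolds}, arXiv:math/0503400 (2005).

\bibitem[PS]{PS} P. Polesello and P. Schapira, \emph{Stacks of quantization-deformation modules on complex symplectic manifolds}, Int. Math. Res. Not. (2004), no. 49.

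\bibitem[Se]{Se} P. \v Severa, \emph{Quantization of Poisson families and of twisted Poisson structures}, Lett. Math. Phys. 63 (2003).

\bibitem[Y1]{Y1} A. Yekutieli, \emph{MC elements in pronilpotent DG Lie algebras}, J. Pure Appl. Algebra 216 (2012).

\bibitem[Y2]{Y2} A. Yekutieli, \emph{Twisted deformation quantization of algebraic varieties}, Adv. Math. 268 (2015).

\end{thebibliography}

\end{document}
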